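\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mmin}{\overline{\mu}_{\min}}
\newcommand{\mmax}{\overline{\mu}_{\max}}
\newcommand{\drar}{\dashrightarrow}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
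\DeclareMathOperator{\gr}{gr}

\title[Rational points in arbitrary characteristic]{Rational points on varieties with nef anti-canonical class over finite fields of arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G05, 14G15, 14G17, 14J30, 14J32}
\keywords{Nef anti-canonical class, rational points, finite fields}

\begin{document}

\begin{abstract}
Let $X$ be a geometrically integral smooth projective variety over $\Fq$ with $-K_X$ nef of numerical dimension $\nu$. We show that $X$ has a rational point if $\nu+\frac12 b_1(X)\geq \dim X-2$ and $q\geq 13$. The dimension and the characteristic are arbitrary, and the bound on $q$ is optimal. This covers all such 3-folds with $\kappa(X)=-\infty$ or $b_1(X)\neq 0$; in the first case we also allow log canonical pairs. We also extend Esnault's congruence to smooth weak Fano varieties of any dimension.
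\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over any finite field, torsors under Abelian varieties have rational points by a theorem of Lang \cite{Lan55}, and smooth Fano varieties have rational points by a theorem of Esnault \cite{Esn03}. In both cases the anti-canonical class is nef. Over $\mathbb{C}$, varieties with this property are built from Abelian, rationally connected and simply connected $K$-trivial ones \cite{CH19}. Those of the last kind can fail to have points over a field that is small compared with the dimension: the Fermat hypersurface of degree $p-1$ in $\PP^{p-2}_{\mathbb{F}_p}$ is an example. Extending a conjecture of Patakfalvi and Zdanowicz \cite{PZ}, Bernasconi and Filipazzi predicted that this never happens over large fields.

\begin{conjecture*}[\cite{BF25}]
Geometrically integral smooth projective $d$-folds over $\Fq$ with nef anti-canonical class have rational points once $q$ is large in terms of $d$.
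\end{conjecture*}

They proved it for 3-folds with $\kappa(X)=-\infty$ or $b_1(X)\neq0$, assuming $p>5$ and $q>19$. Since then, Auel--Engel--Kedlaya--Shaikh \cite{AEKS26} and Brandhorst--Takada \cite{BT26} have shown that K3 surfaces without rational points exist exactly for $q\leq 11$. As observed in \cite{AEKS26}, this lowers the bound of \cite{BF25} to $q\geq13$. The restrictions $d=3$ and $p>5$ remain, as they come from the Minimal Model Program (MMP) and from vanishing theorems.

Our main result removes both restrictions. Let $\nu(-K_X)$ be the numerical dimension of $-K_X$, and let $\widehat g(X)$ be the maximum of $\frac12b_1$ over the connected finite \'etale covers of $X_{\overline{\mathbb{F}}_q}$. We set
\[
c(X)=\dim X-\nu(-K_X)-\widehat g(X).
\]

\begin{theorem}\label{thm:main}
Let $q$ be a power of any prime. Let $X$ be a geometrically integral smooth projective variety over $\Fq$, of any dimension, with $-K_X$ nef.
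\begin{enumerate}
\item If $c(X)\leq 1$, then $X(\Fq)\neq\emptyset$.
\item If $c(X)=2$ and $q\geq 13$, then $X(\Fq)\neq\emptyset$.
\item If $-K_X$ is big, then $|X(\Fq)|\equiv 1 \pmod q$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:3folds}
Let $X$ be a geometrically integral smooth projective 3-fold over $\Fq$ with $-K_X$ nef, and assume that $\kappa(X)=-\infty$ or $b_1(X)\neq0$. If $q\geq13$, then $X(\Fq)\neq\emptyset$.
\end{corollary}

The bound is optimal. For each $q\leq 11$, let $S$ be a K3 surface with $S(\Fq)=\emptyset$ and let $E$ be an elliptic curve. Then $S\times\PP^a\times E^b$ has $c=2$ and no rational point. For 3-folds in characteristic $p>5$, part (c) is due to Gongyo--Nakamura--Tanaka \cite{GNT19}. We do not prove the conjecture when $c(X)\geq3$.

\subsection{Singular 3-folds}

The main theorem of \cite{BF25} is proved there for log canonical pairs. We extend this version to all characteristics too, and we identify the exceptions over small fields.

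\begin{theorem}\label{thm:lc}
Let $(X,\Delta)$ be a geometrically integral projective log canonical 3-fold pair over any finite field $\Fq$. Assume that $-(K_X+\Delta)$ is nef and that a resolution of $X$ has Kodaira dimension $-\infty$. If $X(\Fq)=\emptyset$, then $X$ has a dominant rational map to a K3 surface $S$ over $\Fq$ with $S(\Fq)=\emptyset$. In particular, $X(\Fq)\neq\emptyset$ if $q\geq13$.
\end{theorem}

For smooth $X$, such a map conversely forces $X(\Fq)=\emptyset$, by the Lang--Nishimura lemma.

\subsection{Outline of the proof}

In \cite{BF25}, a point is found on the base of a Mori fiber space and then lifted. We keep these two steps, but we use a non-uniruled base $Y$, obtained by repeatedly contracting chains of rational curves.

In Section \ref{sec:lift}, we lift rational points from $Y$ to $X$. The argument adapts the congruences of Esnault \cite{Esn03}, Kahn \cite{Kah02} and Fakhruddin--Rajan \cite{FR05} to finite quotients of smooth varieties, so that alterations can replace resolutions.

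In Section \ref{sec:base}, we study $Y$. The geometric generic fiber of $X\drar Y$ may be very singular, or even non-reduced. Following Ejiri--Patakfalvi \cite{EP23}, we use the trace of the absolute Frobenius of the total space, which only involves the singularities of the generic fiber itself. This bounds the canonical class of a purely inseparable cover of $Y$. In \cite{BF25}, a bound of this kind comes from Witaszek's formula in relative dimension one \cite{Wit21}. Our cover is instead the field of definition of a strong Harder--Narasimhan quotient. A perturbation of the same argument bounds $\dim Y$.

\begin{theorem}\label{thm:nu}
Let $X$ be a geometrically integral smooth projective variety over a perfect field of characteristic $p>0$ with $-K_X$ nef. If $X\drar Y$ is a dominant rational map to a non-uniruled variety, then $\nu(-K_X)\leq\dim X-\dim Y$.
\end{theorem}

In characteristic $0$, this inequality answers a question of Hacon and McKernan. It is due to Ejiri--Gongyo \cite{EG19} for the Iitaka dimension and to Campana--Cao--Matsumura \cite{CCM21} for the numerical dimension.

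In Section \ref{sec:points}, we assemble the proofs. As in \cite{PZ,Eji23}, the first Betti number enters through a splitting of the Albanese morphism, which we take from the recent work of Fan--Zhang \cite{FZ26}. The proof of Theorem \ref{thm:main} uses the MMP only for surfaces.

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item The field $k$ is perfect of characteristic $p>0$. Varieties are geometrically integral. All maps are defined over $k$, except for the absolute Frobenius $F$.
\item \emph{Uniruled} means geometrically uniruled, possibly inseparably. This property is invariant under purely inseparable extensions of the function field, and a generically finite cover of a non-uniruled variety is not uniruled.
\item A \emph{fibration} is a dominant rational map whose generic fiber is geometrically irreducible, possibly of dimension $0$. A composition of fibrations is a fibration.
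\item A \emph{purely inseparable cover} is a finite morphism of normal varieties inducing a purely inseparable, possibly trivial, extension of function fields.
\item If $S\drar Y$ is a purely inseparable dominant map over $\Fq$, then a power of the $q$-Frobenius of $S$ factors through it. We refer to the resulting fibration $Y\drar S$ over $\Fq$ as a \emph{reverse map}.
\item A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\QQ$-divisor with $K_X+\Delta$ $\QQ$-Cartier.
\item Let $Z$ be a regular scheme essentially of finite type over $k$, and let $B\geq0$ be a $\QQ$-divisor. Then $(Z,B)$ is \emph{sharply $F$-pure} if, for some $e\geq1$, the trace map $F^e_*\cO_Z((1-p^e)K_Z-\lceil(p^e-1)B\rceil)\to\cO_Z$ is surjective.
\end{enumerate}

\subsection{Surfaces and rational curves}

The next statement combines \cite{Lan55}, \cite[Proposition 3.4]{BF25} and \cite[Theorem 1]{AEKS26} (see also \cite{BT26}). All of these hold in every characteristic.

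\begin{theorem}\label{thm:surfaces}
Let $S$ be a smooth projective variety over $\Fq$ with $\dim S\leq2$ and $K_S\equiv0$. If $S(\Fq)=\emptyset$, then $S$ is a K3 surface and $q\leq11$.
\end{theorem}

We use two classical sources of rational curves.

\begin{theorem}\label{thm:curves}
Over an algebraically closed field, the following hold.
\begin{enumerate}
\item \textup{(Miyaoka--Mori \cite{MM86})} Let $C$ be an integral projective curve in the smooth locus of a normal projective variety $Y$. If $K_Y\cdot C<0$, then every point of $C$ lies on a rational curve.
\item \textup{(Abhyankar \cite[VI.1.2]{Kol96})} Let $\pi\colon U\to X$ be a proper birational morphism with $U$ normal and $X$ smooth. Then every exceptional divisor is covered by rational curves contracted by $\pi$.
\end{enumerate}
\end{theorem}

\subsection{Slopes on the base of a fibration}

\begin{setup}\label{setup}
Let $X$ be a normal projective variety of dimension $d$ with a very ample divisor $H$. Let $\pi\colon U\to X$ be a projective birational morphism with $U$ normal. Let $f\colon U\to Y$ be a fibration that is an equidimensional morphism onto a normal projective variety of dimension $n\geq1$. We denote by $Z$ the generic fiber of $f$.
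\end{setup}

By flattening, equidimensionality can always be achieved by birational modifications of $Y$ and $U$ that do not change $Z$. It allows us to pull back Weil divisors. For a Weil divisor $P$ on $Y$, we set
\[
\deg P=\pi_*f^*P\cdot H^{d-1}.
\]
The degree vanishes on principal divisors and is non-negative on effective ones. A prime divisor has degree $0$ exactly when its preimage is $\pi$-exceptional. There are finitely many such divisors, and we call the others \emph{relevant}. On a purely inseparable cover $\rho\colon Y'\to Y$, we set $\deg P'=\deg(\rho_*P')/\deg\rho$. Thus $\rho^*$ preserves degrees. The conventions below apply on all these covers.

A \emph{sheaf} will be a non-zero torsion-free coherent sheaf, and tensor products and pull-backs are taken modulo torsion. A \emph{map} of sheaves is a linear map between the generic stalks that is regular at the generic point of every relevant divisor. After twisting the target by a divisor of degree $0$, it becomes a homomorphism in codimension one. Hence the usual slope inequalities hold for such maps.

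The slope $\mu=\deg/\rk$ gives Harder--Narasimhan filtrations. A sheaf is \emph{strongly semistable} if it is semistable on every purely inseparable cover. We put
\[
\mmin(\cE)=\inf_\rho\mu_{\min}(\rho^*\cE),\qquad \mmax(\cE)=\sup_\rho\mu_{\max}(\rho^*\cE)=-\mmin(\cE^\vee),
\]
where $\rho$ runs over these covers. We always view $F^{e*}\cE$ and $F^e_*\cE$ as sheaves on the same variety as $\cE$. In particular, $\mmax(F^{e*}\cE)=p^e\,\mmax(\cE)$.

A non-zero map $\cE\to\cE'$ gives $\mmin(\cE)\leq\mmax(\cE')$, and a generically surjective one gives $\mmin(\cE)\leq\mmin(\cE')$. For a filtered sheaf, $\mmin$ is at least the minimum of its values on the graded pieces of positive rank.

For degrees given by a polarization, the next lemma is due to Langer \cite{Lan04} and Ramanan--Ramanathan \cite{RR84}. We recall the arguments, since our degree is more general.

\begin{lemma}\label{lem:slopes}
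In Setup \ref{setup}, the following hold.
\begin{enumerate}
\item On some purely inseparable cover, the Harder--Narasimhan factors of a given sheaf $\cE$ are strongly semistable.
\item We have $\mmin(\cE_1\otimes\cE_2)=\mmin(\cE_1)+\mmin(\cE_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Pi_e$ be $p^{-e}$ times the Harder--Narasimhan polygon of $F^{e*}\cE$. These polygons increase with $e$. They are bounded because $\cE$ embeds in a sum of line bundles, so they have a limit $\Pi$. An interior vertex $r$ of $\Pi$ is a vertex of $\Pi_e$ for $e\gg0$, and corresponds to a subsheaf $\cE_e$ of rank $r$. If $F^*\cE_e$ and $\cE_{e+1}$ differ generically, their intersection and sum give $2\Pi_e(r)\leq\Pi(r-j)+\Pi(r+j)$ for some $j\geq1$. As $r$ is a vertex, this fails for $e\gg0$. Hence $\Pi_e(r)$ is eventually constant, and $\Pi_e=\Pi$ for $e\gg0$.

(b) By (a), it suffices to take $\cE_i$ strongly semistable, of rank $r_i$ and slope $\mu_i$, and to show that $\cE_1\otimes\cE_2$ is semistable. Let $\mathcal N$ be the determinant of a subsheaf of rank $s$. Generically it is spanned by a vector $v$ of $\bigwedge^s(\cE_1\otimes\cE_2)$. If $v$ is semistable for $\mathrm{SL}_{r_1}\times\mathrm{SL}_{r_2}$, an invariant of degree $m$ not vanishing at $v$ gives a non-zero map $\mathcal N^{m}\to\bigotimes_i(\det\cE_i)^{ms/r_i}$.

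Otherwise, Kempf's optimal destabilizing flag \cite{Kem78} is defined over the perfect closure of the function field. On a purely inseparable cover, it gives decreasing weighted filtrations of the $\cE_i$ with $\sum_w w\rk\gr^w\cE_i=0$. By \cite[Proposition 1.12]{RR84}, the leading term of $v$ is semistable for the Levi subgroup after twisting by the character dual to the weights. A semi-invariant then gives a non-zero map
\[
\mathcal N^{m}\to\bigotimes_i(\det\cE_i)^{ms/r_i}\otimes\bigotimes_{i,w}(\det\gr^w\cE_i)^{bw}
\]
with $m,b>0$. Since $\cE_i$ is semistable on the cover, $\sum_ww\deg\gr^w\cE_i\leq0$. In both cases, we get $\deg\mathcal N\leq s(\mu_1+\mu_2)$.
\end{proof}

We call the filtration in (a) the \emph{strong Harder--Narasimhan filtration}.

\begin{lemma}\label{lem:nonneg}
In Setup \ref{setup}, if $Y$ is not uniruled, then $\deg K_{Y'}\geq0$ for every purely inseparable cover $Y'\to Y$.
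\end{lemma}

\begin{proof}
We may assume that $k$ is algebraically closed and uncountable. Let $C\subset X$ be the intersection of $d-1$ general members of $|H|$. Then $\pi$ is an isomorphism over $C$. By equidimensionality, $f(C)$ avoids the singular locus of $Y$ and the image of the singular locus of $Y'$. A Frobenius cover of the normalization of $C$ lifts to $Y'$, and the degree of $K_{Y'}$ on it is a positive multiple of $\deg K_{Y'}$. These curves pass through a general point of $Y'$, so Theorem \ref{thm:curves}(a) gives the claim.
\end{proof}

\section{Lifting rational points along chains of rational curves}\label{sec:lift}

In this section $k=\Fq$, and no assumption is made on the canonical class or on the singularities.

\begin{theorem}\label{thm:lift}
Every projective variety $X$ over $\Fq$ has a fibration $X\drar Y$ onto a non-uniruled normal projective variety with the following properties.
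\begin{enumerate}
\item If there is a dominant generically finite map $S\drar Y$ from a smooth projective variety with $S(\Fq)\neq\emptyset$, then $X(\Fq)\neq\emptyset$.
\item If $Y$ is a point and $X$ is smooth, then $|X(\Fq)|\equiv1\pmod q$.
\end{enumerate}
\end{theorem}

Fix an uncountable algebraically closed field $\Omega\supset k$. We call a point of $X(\Omega)$ \emph{generic} if it lies over the generic point of $X$. A \emph{chain} is a sequence of generic points $x_0,\dots,x_l$ together with irreducible rational curves $R_i\subset X_\Omega$ containing $x_{i-1}$ and $x_i$. We then write $x_0\sim x_l$. Birational and purely inseparable maps induce bijections on generic points and on chains.

\begin{definition}
A fibration $f\colon X\drar Y$ of projective varieties is a \emph{chain fibration} if any two generic points with the same image are joined by a chain whose curves are contracted by $f$.
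\end{definition}

The following is a birational variant of the rational quotient of Campana and Koll\'ar--Miyaoka--Mori; cf.\ \cite[IV.4]{Kol96}.

\begin{lemma}\label{lem:quotient}
A uniruled projective variety $X$ has a chain fibration $X\drar Y$ with $\dim Y<\dim X$.
\end{lemma}

\begin{proof}
Choose $x\sim x'$ such that the transcendence degree $r$ of $k(x,x')$ over $k(x)$ is maximal. As $X$ is uniruled, $r\geq1$. Let $W\subset X_\Omega$ be the locus of $x'$ over $\overline{k(x)}$, that is, the smallest closed set defined over this field and containing $x'$. It is irreducible of dimension $r$. Its very general points are conjugate to $x'$ over $k(x)$, so they are equivalent to $x$ and to $x'$.

Let $T\ni x'$ be an irreducible closed set whose very general point $u$ is equivalent to $x'$. The locus of $u$ over $\overline{k(x)}$ has dimension at most $r$. It contains $T$, hence $x'$, hence $W$. So it equals $W$, and $T\subset W$. Thus $W$ is the largest irreducible closed set through $x'$ whose very general points are equivalent to $x'$.

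Since $\operatorname{Aut}(\Omega/k)$ is transitive on generic points, every generic point $u$ has such a largest set $W(u)$, of dimension $r$. It is stable under $\operatorname{Aut}(\Omega/k(u))$, so its Chow point is rational over the perfect closure of $k(u)$. Raising the Chow coordinates to a $q^e$-th power, we obtain a dominant map $f\colon X\drar Y$ over $k$ such that, on generic points, $f(u)=f(u')$ if and only if $W(u)=W(u')$.

If $W(u)=W(u')$, then $u\sim u'$, as both are equivalent to a very general point of this set. Conversely, if $u'\in W(u)$ and $u'\sim u$, then $W(u)\subset W(u')$, and equality holds for dimension reasons. Hence the closure of the fiber of $f$ through $u$ is the irreducible set $W(u)$. Finally, every rational curve through $u$ lies in $W(u)$ by maximality, so it is contracted by $f$.
\end{proof}

A \emph{quotient variety} is a variety $V=\widetilde V/G$, with $\widetilde V$ a smooth projective $k$-scheme and $G$ a finite group. By \cite[Corollary 5.15]{dJ97}, every projective variety is the target of a purely inseparable alteration from a quotient variety. The rational Chow groups and the $\ell$-adic cohomology of $V$ are the $G$-invariants of those of $\widetilde V$. The calculus of correspondences with rational coefficients works as in the smooth case \cite[Examples 8.3.12 and 16.1.13]{Ful98}.

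\begin{lemma}\label{lem:congruence}
Let $f\colon V\to V'$ be a morphism of quotient varieties that is a chain fibration. Then $|V(\Fq)|\equiv|V'(\Fq)|\pmod q$.
\end{lemma}

\begin{proof}
Let $r$ be the relative dimension and $h$ a very ample class on $V$. Write $f_*h^r=\delta[V']$ with $\delta>0$. Let $\Gamma$ be the self-correspondence $\delta^{-1}h^r\circ f^*\circ f_*$ of $V$.

Let $x\in V(\Omega)$ be generic. Cutting the fiber through $x$ with $r$ very general hyperplanes, we represent $\Gamma_*[x]$ by a cycle of degree $1$ made of generic points of $V$ in that fiber. Each of them is joined to $x$ by a chain. Hence $\Gamma_*[x]=[x]$ in $\mathrm{CH}_0(V_\Omega)_\QQ$. By the argument of Bloch--Srinivas \cite{BS83}, the difference between the diagonal and $\Gamma$ is represented by a cycle supported on $D\times V$, for some divisor $D\subset V$.

Write $H^i$ for geometric $\ell$-adic cohomology, $\ell\neq p$. It follows that, for all $\alpha\in H^i(V)$,
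\[
\alpha-\delta^{-1}f^*f_*(h^r\alpha)\in N^i:=\ker\big(H^i(V)\to H^i(V\setminus D)\big).
\]
So the cokernel of the injection $f^*\colon H^i(V')\to H^i(V)$ is a quotient of $N^i$. The space $N^i$ embeds in the analogous kernel on $\widetilde V$. By purity of $H^i(\widetilde V)$, the latter is the image of the Gysin map from $H^{i-2}(D')(-1)$, where $D'$ is a smooth projective alteration of the preimage of $D$. Hence the Frobenius eigenvalues on $N^i$ are $q$ times algebraic integers. We conclude by the trace formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
By Lemma \ref{lem:quotient}, there are chain fibrations
\[
X=X_0\drar X_1\drar\cdots\drar X_s=Y
\]
with $Y$ normal and not uniruled. Allowing a birational step, we may assume $s\geq1$.

(a) We first arrange that $|S(\Fq)|=1$. This is automatic if $\dim S=0$. Otherwise, Poonen's Bertini theorem with local conditions \cite[Theorem 1.2]{Poo04} gives a smooth ample divisor in $S\times\PP^1$ containing exactly one rational point. It is geometrically connected and surjects onto $S$, and we replace $S$ with it.

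Set $V_s=S$. Suppose that we have a quotient variety $V_{i+1}$ with a dominant generically finite map to $X_{i+1}$. The fiber product of $X_i$ and $V_{i+1}$ over the generic point of $X_{i+1}$ is irreducible. Choose a projective model of its reduction with morphisms to $X_i$ and $V_{i+1}$, and let $V_i$ be a quotient variety that is a purely inseparable alteration of this model.

Then $V_i\to X_i$ is generically finite, so a point of $V_i$ is generic exactly when its image is. Moreover, the geometric generic fibers of $V_i\to V_{i+1}$ and $X_i\drar X_{i+1}$ agree up to birational and purely inseparable maps. Hence $V_i\to V_{i+1}$ is a chain fibration. Lemma \ref{lem:congruence} gives $|V_0(\Fq)|\equiv1\pmod q$, and $V_0$ maps to $X$.

(b) Take $S=Y$. Then every $V_i\to X_i$ is purely inseparable. In particular $V_0\to X$ is a chain fibration, and we apply Lemma \ref{lem:congruence} to it.
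\end{proof}

\section{Non-uniruled images of pairs with nef anti-canonical class}\label{sec:base}

\subsection{The cover attached to a sheaf}

We work in Setup \ref{setup}. Let $\cG$ be a sheaf on $Y$. The last quotient of its strong Harder--Narasimhan filtration is a closed point of a Grassmannian over $k(Y)$, whose residue field is purely inseparable over $k(Y)$. We call the normalization $\rho\colon Y'\to Y$ of $Y$ in this field the \emph{cover attached to $\cG$}. On $Y'$ we have an exact sequence
\[
0\to\cS\to\rho^*\cG\to\cQ\to0,
\]
with $\cQ$ strongly semistable of slope $\mmin(\cG)$, and with $\mmin(\cS)>\mu(\cQ)$ unless $\cS=0$. If $\cS=0$, then $Y'=Y$. For earlier comparisons between instability and canonical classes under inseparable maps, see \cite{Lan15}.

\begin{lemma}\label{lem:cover}
Let $\rho\colon Y'\to Y$ be the cover attached to $\cG$.
\begin{enumerate}
\item If $\rho$ is not an isomorphism, then $\deg K_{Y'}<\deg K_Y$.
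\item Suppose that, for infinitely many $e$, there are sheaves $\cG_e$ and generically surjective maps $F^e_*\cG_e\to\cG$, with $\liminf p^{-e}\,\mmin(\cG_e)\geq t$. Then
\[
\deg K_{Y'}\leq\mmin(\cG)-t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Discarding a subset of codimension $2$, we may assume that $Y$ and $Y'$ are smooth, that $\rho$ is flat and that the given sheaves are locally free. The quotient $\cQ$ defines a $Y$-morphism from $Y'$ to the Grassmann bundle of $\cG$, which is a closed immersion over the generic point. Its differential is a generically surjective homomorphism $\cS\otimes\cQ^\vee\to\Omega_{Y'/Y}$.

Let $I$ be the ideal of the diagonal in $Y'\times_YY'$; it is nilpotent. For a sheaf $\cE$ on $Y'$, the powers of $I$ filter $\rho^*\rho_*\cE$ with graded pieces $I^l/I^{l+1}\otimes\cE$. The $l$-th piece is generically a quotient of $(\cS\otimes\cQ^\vee)^{\otimes l}\otimes\cE$. By Lemma \ref{lem:slopes}(b), each piece of positive rank has $\mmin\geq\mmin(\cE)$, with strict inequality if $l\geq1$. In particular,
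\begin{equation}\label{eq:push}
\mmin(\rho_*\cE)=\mmin(\rho^*\rho_*\cE)\geq\mmin(\cE).
\end{equation}
Put $\omega_\rho=\cO_{Y'}(K_{Y'}-\rho^*K_Y)$. Duality gives $(\rho_*\cE)^\vee\simeq\rho_*(\cE^\vee\otimes\omega_\rho)$.

(a) Take $\cE=\cO_{Y'}$. The piece $I/I^2=\Omega_{Y'/Y}$ has positive rank, and torsion in the pieces contributes non-negatively to the degree. So $\deg\rho_*\cO_{Y'}>0$. By duality,
\[
-\deg\rho_*\cO_{Y'}=\deg\rho_*\omega_\rho=\deg\rho_*\cO_{Y'}+\deg\rho\cdot\deg\omega_\rho,
\]
whence $\deg\omega_\rho<0$.

(b) Applying \eqref{eq:push} to $\cQ^\vee\otimes\omega_\rho$ and dualizing, we get
\[
\mmax(\rho_*\cQ)\leq\mmin(\cG)+\deg K_Y-\deg K_{Y'}.
\]
The composition $F^e_*\cG_e\to\cG\to\rho_*\cQ$ is non-zero. By duality for $F^e$, it corresponds to a non-zero map $\cG_e\to F^{e*}(\rho_*\cQ)\otimes\cO_Y((1-p^e)K_Y)$. Therefore
\[
\mmin(\cG_e)\leq p^e\,\mmax(\rho_*\cQ)-(p^e-1)\deg K_Y.
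\]
We divide by $p^e$, let $e\to\infty$, and combine the two inequalities.
\end{proof}

\subsection{Direct images}

We remain in Setup \ref{setup} and assume that $Z$ is regular. Let $E$ be the sum of the $\pi$-exceptional prime divisors that do not dominate $Y$. We need to allow arbitrary poles along $E$. For a Weil divisor $D$ on $U$ and a relevant divisor $P$, set
\[
\Lambda_P(D)=\bigcup_{j\geq0}f_*\cO_U(D+jE)_P\subset H^0(Z,D).
\]

\begin{lemma}\label{lem:poles}
Let $L$ be an ample Cartier divisor on $U$. There is an effective divisor $G$ on $Y$ such that $\Lambda_P(mL)\subset(f_*\cO_U(mL)\otimes\cO_Y(mG))_P$ for all $m\geq1$ and all relevant $P$.
\end{lemma}

\begin{proof}
Only the finitely many relevant $P\subset f(E)$ matter. Fix one, with uniformizer $u$, and let $P_0,\dots,P_l$ be the prime divisors of $U$ over it. As $P$ is relevant, we may assume $P_0\not\subset E$.

The ring $R=\bigoplus_{m\geq0}f_*\cO_U(mL)_P$ is a normal domain essentially of finite type over $k$. Since $Z$ is geometrically irreducible, $R_0$ is purely inseparable over $\cO_{Y,P}$, hence local. The formulas $v_i(\sum s_m)=\min_m(\ord_{P_i}s_m+m)$ define divisorial valuations centered at the maximal homogeneous ideal of $R$. By the Izumi--Rees theorem \cite{Ree89}, divisorial valuations centered at the closed point of an excellent normal local domain are linearly comparable. So there is a constant $C$ with $v_0\leq Cv_i$ on $R$ for all $i$.

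Write a non-zero element of $\Lambda_P(mL)$ as $u^{-b}s$, with $s\in R_m\setminus uR_m$. Then $\ord_{P_i}s<\ord_{P_i}u$ for some $i$. Hence $\ord_{P_0}s\leq C'm$, with $C'$ independent of $m$ and $s$. As $u^{-b}s$ is regular along $P_0$, we get $b\leq C'm$.
\end{proof}

Every $\cO_U(D)$ embeds in some $\cO_U(mL)$, so each $\Lambda_P(D)$ is finitely generated. We set $\cG(D)=f_*\cO_U(D+jE)$, with $j$ so large that its stalk at every relevant $P$ is $\Lambda_P(D)$. Its generic stalk is $H^0(Z,D)$, and multiplication gives maps $\cG(D)\otimes\cG(D')\to\cG(D+D')$. If $\cG(D)\neq0$, we put $\lambda(D)=\mmin(\cG(D))$, which does not depend on $j$. By Lemma \ref{lem:slopes}(b),
\begin{equation}\label{eq:super}
\lambda(D+D')\geq\lambda(D)+\lambda(D')
\end{equation}
whenever $H^0(Z,D)\otimes H^0(Z,D')\to H^0(Z,D+D')$ is surjective.

\begin{lemma}\label{lem:theta}
Let $L$ be an ample $\QQ$-Cartier $\QQ$-divisor on $U$. The limit $\theta(L)=\lim\lambda(mL)/m$ over sufficiently divisible $m$ exists, is finite, and is homogeneous in $L$. Moreover:
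\begin{enumerate}
\item $\lambda(mL)\leq m\,\theta(L)$ for sufficiently divisible $m$;
\item $\theta(L+N)\geq\theta(L)$ for every nef $\QQ$-Cartier $\QQ$-divisor $N$; and
\item if $D_e$ are Weil divisors such that $D_e-p^eL$ takes finitely many values, then $\liminf p^{-e}\lambda(D_e)\geq\theta(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m$ sufficiently divisible, $j\mapsto\lambda(jmL)$ is superadditive by \eqref{eq:super}. Fekete's lemma gives the existence of the limit and (a), and homogeneity is clear.

For finiteness, we may assume that $L$ is very ample. Let $T\subset U$ be an integral closed subscheme such that $g=f|_T$ is surjective and generically finite. For a suitable ample divisor $A_Y$ on $Y$, the line bundle $\cO_T(g^*A_Y-L)$ has a non-zero section. Lemma \ref{lem:poles} and restriction to $T$ then give non-zero maps
\[
\cG(mL)\to g_*\cO_T\otimes\cO_Y(m(A_Y+G)).
\]
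Hence $\theta(L)\leq\deg(A_Y+G)$.

(b) For $m$ sufficiently divisible, $\cG(mL)$ is generically generated by global sections, so $\theta\geq0$ on ample divisors. By \eqref{eq:super}, $\theta$ is superadditive on them. Writing $L+N=(1-\epsilon)L+(\epsilon L+N)$, we get $\theta(L+N)\geq(1-\epsilon)\theta(L)$ for all rational $0<\epsilon<1$.

(c) Fix $m$ sufficiently divisible. We can write $D_e=j_emL+R_e$, where $j_e=\lfloor p^e/m\rfloor$ and the Weil divisors $R_e$ lie in a finite set. There is a fixed $j_0$ such that, for $e\gg0$, \eqref{eq:super} gives
\[
\lambda(D_e)\geq(j_e-j_0)\lambda(mL)+\lambda(j_0mL+R_e).
\]
So $\liminf p^{-e}\lambda(D_e)\geq\lambda(mL)/m$, and we let $m$ grow.
\end{proof}

We also need a standard consequence of Fujita vanishing.

\begin{lemma}\label{lem:trace}
Let $\Gamma\geq0$ be a $\QQ$-divisor on $Z$ such that $(p^{e_0}-1)\Gamma$ is integral and the trace $\phi\colon F^{e_0}_*\cO_Z((1-p^{e_0})(K_Z+\Gamma))\to\cO_Z$ is surjective. Let $A$ be an ample Cartier divisor. If $L=aA$ with $a\gg0$, then the trace
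\[
H^0(Z,p^eL+(1-p^e)(K_Z+\Gamma))\to H^0(Z,L)
\]
is surjective for all multiples $e$ of $e_0$.
\end{lemma}

\begin{proof}
Put $L_i=L+(p^{ie_0}-1)(L-K_Z-\Gamma)$. The map is a composition of the maps $H^0(Z,L_{i+1})\to H^0(Z,L_i)$ induced by $\phi$. For $a\gg0$, the divisor $L-K_Z-\Gamma$ is ample, and Fujita vanishing \cite[Theorem 1.5]{Kee03} gives $H^1(Z,\ker\phi\otimes\cO_Z(L_i))=0$ for all $i\geq0$.
\end{proof}

\subsection{The canonical class and the dimension of the base}

\begin{definition}
Let $(X,\Delta)$ be a projective pair. A fibration $X\drar Y$ onto a normal projective variety is \emph{admissible} if it becomes a morphism on a normal projective birational model $\pi\colon U\to X$ with the following property. If $K_U+B=\pi^*(K_X+\Delta)$, then the generic fiber $Z$ is regular, $B|_Z$ is effective, and $(Z,B|_Z)$ is sharply $F$-pure.
\end{definition}

\begin{lemma}\label{lem:smooth-adm}
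If $X$ is smooth, then every fibration $X\drar Y$ onto a non-uniruled normal projective variety is admissible for $(X,0)$, with $B|_Z=0$.
\end{lemma}

\begin{proof}
Let $U$ be the normalized graph. As $X$ is smooth, the exceptional locus of $\pi$ is a divisor. By Theorem \ref{thm:curves}(b), it is geometrically covered by rational curves contracted by $\pi$. These are not contracted in $Y$, since $U\to X\times Y$ is finite. So the exceptional locus does not dominate $Y$, and $\pi$ is an isomorphism along $Z$.
\end{proof}

Let $X\drar Y$ be admissible, with $-(K_X+\Delta)$ nef and $\dim Y\geq1$. After flattening, we are in Setup \ref{setup}. The divisor $M=-(K_U+B)$ is nef. For a Cartier divisor $L$ on $U$, set
\[
D_e=p^eL+(1-p^e)K_U-\lceil(p^e-1)B\rceil.
\]
Then $D_e-p^e(L+M)$ takes finitely many values. The divisor $B$ is effective on $U\setminus E$, so the trace sends $F^e_*\cO_U(D_e)$ to $\cO_U(L)$ on this open set. We obtain maps
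\begin{equation}\label{eq:trace}
F^e_*\cG(D_e)\to\cG(L).
\end{equation}

\begin{proposition}\label{prop:base}
In this situation, there is a purely inseparable cover $Y'\to Y$ with $\deg K_{Y'}\leq0$.
\end{proposition}

\begin{proof}
Choose $e_0$ as in the definition of sharp $F$-purity, and put $\Gamma=\lceil(p^{e_0}-1)B|_Z\rceil/(p^{e_0}-1)$. If $e_0$ divides $e$, then $\lceil(p^e-1)B|_Z\rceil\leq(p^e-1)\Gamma$. Let $L$ be a sufficiently large and divisible multiple of an ample divisor on $U$. By Lemma \ref{lem:trace}, the maps \eqref{eq:trace} are generically surjective for these $e$. By Lemma \ref{lem:theta},
\[
\liminf p^{-e}\lambda(D_e)\geq\theta(L+M)\geq\theta(L)\geq\lambda(L).
\]
By Lemma \ref{lem:cover}(b), the cover attached to $\cG(L)$ has the required property.
\end{proof}

\begin{corollary}\label{cor:base}
Let $(X,\Delta)$ be a projective pair with $-(K_X+\Delta)$ nef. Let $X\drar Y$ be an admissible fibration with $Y$ not uniruled and $\dim Y\in\{1,2\}$. Then there is a purely inseparable dominant map $S\drar Y$ from a smooth projective variety with $K_S\equiv0$.
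\end{corollary}

\begin{proof}
Let $Y'$ be as in Proposition \ref{prop:base}. The divisor of zeros of a non-constant rational function on $Y'$ has positive degree, because a $p$-power of the function is a non-constant function on $X$. Hence $h^0(Y',mK_{Y'})\leq1$ for all $m\geq1$, and a resolution of $Y'$ has Kodaira dimension at most $0$. It is not uniruled. By the classification of curves and surfaces, its minimal model $S$ over $k$ has $K_S\equiv0$.
\end{proof}

For Theorem \ref{thm:nu}, we need to bound sections in terms of slopes.

\begin{lemma}\label{lem:sections}
In Setup \ref{setup}, assume that $k$ is algebraically closed. Let $\cG$ be a sheaf on $Y$ and let $j>2\mu_{\max}(\cG)$ be a positive integer. Then $h^0(Y,\cG)\leq2\binom{n+j-1}{n}\rk\cG$.
\end{lemma}

\begin{proof}
Suppose not. Among the non-zero subspaces $V\subset H^0(Y,\cG)$, choose one maximizing $\dim V/r$, where $r$ is the rank of the subsheaf $\cG'$ generated by $V$. Then $\dim V>2\binom{n+j-1}{n}r$.

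Let $x\in X$ be a general closed point and $y\in Y$ its image, so that $\cG'$ is locally free at $y$. The elements of $V$ vanishing to order at least $j$ at $y$, as sections of $\cG'$, form a subspace of dimension at least $\frac12\dim V$. By maximality, they generate a subsheaf of rank at least $r/2$. Taking exterior products, we find a non-zero section of $\det\cG'$ whose divisor $P$ has multiplicity at least $jr/2$ at $y$. Then $\pi_*f^*P$ has multiplicity at least $jr/2$ at $x$. As $H$ is very ample, $\deg P\geq jr/2$. So $\mu(\cG')\geq j/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nu}]
We may assume that $k$ is algebraically closed and that $n=\dim Y\geq1$. Replacing $k(Y)$ with its algebraic closure in $k(X)$, we may assume that the map is a fibration onto a normal projective variety. By Lemma \ref{lem:smooth-adm}, we are in the situation of Proposition \ref{prop:base}, with $B|_Z=0$ and $M=-\pi^*K_X$.

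{\bf Step 1:} We reduce to the case where every semistable sheaf on $Y$ is strongly semistable.

By Proposition \ref{prop:base} and Lemma \ref{lem:nonneg}, some purely inseparable cover has $\deg K_{Y'}=0$. For $e\gg0$, the $e$-th relative Frobenius of $Y'$ over $k$ factors as $Y'\to Y\to Y''$, and it pulls $K_{Y''}$ back to $p^eK_{Y'}$. We replace $Y$ with $Y''$. This preserves Setup \ref{setup}, the scheme $Z$ and non-uniruledness, and now $\deg K_Y=0$. By Lemmas \ref{lem:cover}(a) and \ref{lem:nonneg}, the cover attached to any sheaf on $Y$ is trivial. Thus $\mmin=\mu_{\min}$ on $Y$.

{\bf Step 2:} Let $A$ be an ample Cartier divisor on $U$. We show that
\[
\mu_{\max}(\cG(mM+A))\leq\theta(A)\qquad\text{for all }m\geq1.
\]

Put $N=mM+A$. Let $\cE\subset\cG(N)$ be the maximal destabilizing subsheaf, and let $s\in H^0(Z,N)$ be a non-zero element of its generic stalk. Choose $e_0\gg0$ and put $\delta=1/(p^{e_0}-1)$. Then $\delta m\leq1$, and since $Z$ is regular, $\Gamma=\delta\operatorname{div}(s)$ satisfies the hypothesis of Lemma \ref{lem:trace}. Take $L=aA$ with $a$ sufficiently large and divisible. For multiples $e$ of $e_0$, set
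\[
j_e=\delta(p^e-1),\qquad\cG_e=\cE^{\otimes j_e}\otimes\cG(D_e-j_eN).
\]
The generic image of the multiplication $\cG_e\to\cG(D_e)$ contains $s^{j_e}H^0(Z,D_e-j_eN)$, which equals $H^0(Z,p^eL+(1-p^e)(K_Z+\Gamma))$. By Lemma \ref{lem:trace}, composing with \eqref{eq:trace} gives generically surjective maps $F^e_*\cG_e\to\cG(L)$.

We have $L+M-\delta N=(a-\delta)A+(1-\delta m)M$. Step 1 and Lemmas \ref{lem:slopes}(b) and \ref{lem:theta} give
\[
\liminf p^{-e}\,\mmin(\cG_e)\geq\delta\mu(\cE)+(a-\delta)\theta(A),
\]
while $\mmin(\cG(L))\leq a\,\theta(A)$. By Lemmas \ref{lem:nonneg} and \ref{lem:cover}(b), the cover $Y'$ attached to $\cG(L)$ satisfies
\[
0\leq\deg K_{Y'}\leq\delta\big(\theta(A)-\mu(\cE)\big).
\]
This is the claim. Note that $\delta$ and $a$ depend on $m$, but the resulting bound does not.

{\bf Step 3:} We conclude.

By Step 2 and Lemma \ref{lem:sections}, there is a constant $C$, independent of $m$, with
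\[
h^0(U,mM+A)\leq C\dim_{k(Y)}H^0(Z,mM+A)=O(m^{d-n}).
\]
Put $\nu=\nu(-K_X)=\nu(M)$, and take $A=bA_0$ with $A_0$ ample and $b\gg0$. By Fujita vanishing, the left-hand side is the polynomial $\chi(U,mM+bA_0)$. Its coefficient of $m^\nu$ is a polynomial in $b$, in which $b^{d-\nu}$ appears with a positive multiple of $M^\nu\cdot A_0^{d-\nu}>0$. So this coefficient is non-zero for $b\gg0$, and $\nu\leq d-n$.
\end{proof}

\section{Rational points on varieties with nef anti-canonical class}\label{sec:points}

From now on, $k=\Fq$.

\subsection{Smooth varieties}

We first check that the splitting of Fan--Zhang can be obtained over the ground field.

\begin{proposition}\label{prop:albanese}
Let $X$ be a smooth projective variety over $\Fq$ with $-K_X$ nef. There are a closed subvariety $T\subset X$, an Abelian variety $A$ of dimension $\frac12b_1(X)$, a finite \'etale cover $X'\to X$ and a finite universal homeomorphism $T\times A\to X'$, all defined over $\Fq$.
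\end{proposition}

\begin{proof}
The Albanese torsor has a rational point by \cite{Lan55}. So we have an Albanese morphism $\alpha\colon X\to A$ over $k$. We use the following results over $\overline k$.
\begin{itemize}
\item We have $\alpha_*\cO_X=\cO_A$ \cite[Corollary 1.3]{FZ26}.
\item There is an $\alpha$-ample Cartier divisor $D$ such that $\cR_m=\alpha_*\cO_X(mD)$ is a numerically flat vector bundle for all $m\geq0$ \cite[Theorem 4.1]{FZ26}. The proof there starts from an arbitrary very ample divisor $D_0$ and takes $D=rlD_0-\alpha^*\det\alpha_*\cO_X(lD_0)$ for suitable positive integers $r$ and $l$. So we may take $D$ defined over $k$.
\item A numerically flat bundle on $A$ becomes a sum of algebraically trivial line bundles after an isogeny \cite[Theorem 3.2]{FZ26}.
\end{itemize}
We now argue as in \cite[Proposition 3.4]{FZ26}. Replacing $D$ with a multiple, we may assume that $\bigoplus\cR_m$ is generated by $\cR_1$. Algebraically trivial line bundles over $\overline k$ are torsion. Hence, for some $N\geq1$, the bundle $[N]^*\cR_1$ is trivial over $\overline k$, and therefore over $k$. Each $[N]^*\cR_m$ is then globally generated and numerically flat, so it is trivial as well. Thus $\bigoplus[N]^*\cR_m$ is a constant sheaf of algebras, and
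\[
X\times_{A,[N]}A\simeq X_0\times A
\]
over $k$, where $X_0=\alpha^{-1}(0)$. The generic fiber of $\alpha$ is geometrically irreducible, hence so is $X_0$. Therefore $T=(X_0)_{\mathrm{red}}$ is a variety. Finally, factor $[N]$ as a purely inseparable isogeny $A\to A'$ followed by an \'etale isogeny $A'\to A$, and set $X'=X\times_AA'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $-K_X$ is big, Theorem \ref{thm:nu} shows that the variety $Y$ of Theorem \ref{thm:lift} is a point. This gives (c).

For (a) and (b), we first reduce to the case $b_1(X)=2\widehat g(X)$. Note that $\widehat g(X)\leq\dim X$, since the Albanese morphisms of the \'etale covers are surjective. The group $\pi_1(X_{\overline k})$ is topologically finitely generated, so each open subgroup contains an open characteristic subgroup. The surjection $\pi_1(X)\to\widehat{\mathbb Z}$ splits. Hence every connected finite \'etale cover of $X_{\overline k}$ is dominated by a geometrically connected one defined over $k$. Passing to such a cover preserves $\nu(-K_X)$ and does not decrease $b_1$, and its rational points map to rational points of $X$. This gives the reduction.

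Let $T$, $A$ and $X'$ be as in Proposition \ref{prop:albanese}, and let $T\drar Y$ be as in Theorem \ref{thm:lift}. Using a reverse map of $T\times A\to X'$, we get fibrations
\[
X'\drar T\times A\drar Y\times A\to Y.
\]
The variety $X'$ is smooth with $-K_{X'}$ nef, and $Y\times A$ is not uniruled. By Theorem \ref{thm:nu},
\[
\dim Y\leq\dim X-\nu(-K_X)-\dim A=c(X)\leq2.
\]
If $Y$ is a point, put $S=Y$. Otherwise, Lemma \ref{lem:smooth-adm} and Corollary \ref{cor:base}, applied to $X'\drar Y$, give a purely inseparable map $S\drar Y$ with $S$ smooth projective and $K_S\equiv0$. By Theorem \ref{thm:surfaces}, we have $S(\Fq)\neq\emptyset$ if $c(X)\leq1$ or $q\geq13$. Then Theorem \ref{thm:lift}(a) gives a rational point on $T\subset X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3folds}]
Numerically trivial line bundles over a finite field are torsion. So $\kappa(X)=-\infty$ implies $\nu(-K_X)\geq1$, while $b_1(X)\neq0$ implies $\widehat g(X)\geq1$. In both cases $c(X)\leq2$.
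\end{proof}

\subsection{Log canonical 3-fold pairs}

Projective log resolutions of 3-folds exist in every characteristic \cite{CP19}, and they can be chosen so that the exceptional divisor supports a relatively ample divisor \cite{KW21}.

\begin{lemma}\label{lem:uniruled}
A 3-fold $X$ as in Theorem \ref{thm:lc} is uniruled.
\end{lemma}

\begin{proof}
Let $\sigma\colon W\to X$ be a projective resolution. By the duality between pseudo-effective divisors and movable curves (\cite{BDPP13}; see \cite[Theorem 2.22]{FL17} in positive characteristic) and Theorem \ref{thm:curves}(a), it suffices to show that $K_W$ is not pseudo-effective.

Suppose that it is, and let $H$ be ample on $X$. Then $K_X\cdot H^2\geq0$. As $-(K_X+\Delta)$ is nef, this forces $\Delta=0$ and $K_X\equiv0$. Since $k$ is finite, $K_X\sim_\QQ0$, and so $K_W\sim_\QQ G$ with $G$ exceptional. As $\kappa(W)=-\infty$, some component $G_1$ of $G$ has a coefficient $-b<0$.

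For every rational $\epsilon>0$, the divisor $G+\epsilon\sigma^*H$ is big. Hence there is $\Theta\sim_\QQ\epsilon H$ with $G+\sigma^*\Theta\geq0$. Pushing forward gives $\Theta\geq0$, and then $\sigma^*\Theta\geq bG_1$. Intersecting with the square of an ample divisor on $W$ gives a contradiction for small $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:lc-adm}
Let $(X,\Delta)$ be a projective log canonical 3-fold pair. Every fibration $X\drar Y$ onto a non-uniruled normal projective variety of dimension $1$ or $2$ is admissible.
\end{lemma}

\begin{proof}
Let $\pi\colon U\to X$ be the normalized graph, with $K_U+B=\pi^*(K_X+\Delta)$.

{\bf Step 1:} We show that $B|_Z$ is effective.

For this we may work over $\overline k$. Let $G$ be a component of $B$ with negative coefficient; it is $\pi$-exceptional. As in Lemma \ref{lem:smooth-adm}, it suffices to show that $G$ is covered by rational curves contracted by $\pi$.

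Suppose that $\pi(G)$ is a curve. On the minimal resolution of $X$ at the generic point of this curve, the crepant boundary is effective. So $G$ is exceptional over this resolution, and Theorem \ref{thm:curves}(b) applies.

Suppose that $\pi(G)$ is a point and that $G$ is not uniruled. By Theorem \ref{thm:curves}(b), $G$ appears on every resolution. Take a log resolution $W\to X$ with a relatively ample exceptional divisor. Let $\Theta$ be the sum of the reduced exceptional divisor and the strict transform of $\Delta$. In every characteristic, a $(K_W+\Theta)$-MMP over $X$ can be run and terminates, by \cite[Theorem 9]{Kol21}, which extends \cite{HW22}. By the negativity lemma, it contracts every exceptional divisor of positive log discrepancy, and in particular $G$. At that step, adjunction shows that the canonical class of the normalization of $G$, plus an effective divisor, is negative on a covering family of curves. So the surface $G$ is ruled, a contradiction.

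{\bf Step 2:} We modify $U$ so that $(Z,B|_Z)$ is regular and sharply $F$-pure.

If $\dim Y=2$, then $Z$ is a regular curve and the coefficients of $B|_Z$ lie in $[0,1]$, so there is nothing to do.

If $\dim Y=1$, then $(Z,B|_Z)$ is a log canonical surface pair over $k(Y)$. We pass to the minimal resolution. Then we repeatedly blow up the closed points where the crepant boundary has multiplicity at least $1$ and its support does not have simple normal crossings. The boundary stays effective, with coefficients at most $1$. The process stops by embedded resolution of curves on excellent surfaces.

Call the resulting pair $(Z',B')$. Away from finitely many points, $B'$ has simple normal crossings, and at these points it has multiplicity less than $1$. For $e\gg0$, a local equation of $\lceil(p^e-1)B'\rceil$ therefore lies outside $\mathfrak m_z^{[p^e]}$ at every closed point $z\in Z'$. By Fedder's criterion, $(Z',B')$ is sharply $F$-pure. Finally, $Z'\to Z$ is the blow-up of an ideal. We extend this ideal to $U$ and replace $U$ with its normalized blow-up.
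\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lc}]
Assume $X(\Fq)=\emptyset$, and let $X\drar Y$ be as in Theorem \ref{thm:lift}. Then $\dim Y\leq2$ by Lemma \ref{lem:uniruled}, and $Y$ is not a point by Theorem \ref{thm:lift}(a). By Lemma \ref{lem:lc-adm} and Corollary \ref{cor:base}, there is a purely inseparable map $S\drar Y$ with $S$ smooth projective and $K_S\equiv0$. Again by Theorem \ref{thm:lift}(a), we have $S(\Fq)=\emptyset$. By Theorem \ref{thm:surfaces}, $S$ is a K3 surface and $q\leq11$. Composing $X\drar Y$ with a reverse map $Y\drar S$ gives the required dominant map.
\end{proof}

\end{document}
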